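\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\zone}{\{0,1\}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\BLOCK}{\textsf{BLOCK}}
\newcommand{\FLATTEN}{\textsf{FLATTEN}}
\newcommand{\Xo}{X_{\mathrm{out}}}
\newcommand{\Xn}{X_{\mathrm{in}}}

\title{Simulating Resolution Without Restarts Via Stifling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every CNF formula with a resolution refutation of size $S$ has a refutation of size quasi-polynomial in $S$ in regWRTI, the proof system that describes non-greedy DPLL search with clause learning and no restarts. If the formula has bounded width, as a 3-CNF does, the size is polynomial in $S$. The same bounds follow for pool resolution. Earlier simulations either added variables and clauses to the formula or applied only to particular families.

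Thus these systems cannot be separated exponentially from resolution, and on bounded-width formulas the question of whether they polynomially simulate resolution has a positive answer. Our tool resembles \emph{stifling}, introduced by Chattopadhyay, Mande, Sanyal and Sherif for lifting to parity decision trees. We make a set of variables irrelevant by fixing others, and then use the irrelevant variables to choose a route through a decision tree.
\end{abstract}

\section{Introduction}

Much of our understanding of SAT solvers comes from comparing them with resolution. Plain DPLL search corresponds to tree-like resolution. With clause learning and restarts, a solver that makes good choices can follow any resolution refutation with polynomial overhead \cite{BKS04,PD11}; see also \cite{AFT11}. Restarts are central to these simulations. A refutation may resolve on the same variable many times, while a search cannot branch on a variable that it has already assigned. A restart frees all the variables at once.

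To study clause learning without restarts, Van Gelder \cite{VG05} defined pool resolution, and Buss, Hoffmann and Johannsen \cite{BHJ08} defined the systems regWRTI and regWRTL. Whether these systems polynomially simulate resolution is asked in \cite{BHJ08,BBJ14,BK14,BT24}. They do simulate it if the formula is first extended with new variables and clauses \cite{HBPV08,BHJ08}. The new variables play no part in the refutation, so the search can run through their assignments and learn one clause for each. For the formula as given, the difficulty is that every variable may be needed throughout the refutation.

Chattopadhyay, Mande, Sanyal and Sherif \cite{CMSS23} met a related difficulty in proving lower bounds for parity decision trees. They call a gadget $k$-stifled if, for any $k$ of its inputs and either output value, the other inputs can be set to force that value. The $k$ inputs then have no effect on the output, and can be spent on steering the computation to a chosen leaf. We use none of their theorems, but we use their term for the following similar notion.

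\begin{definition}\label{def:stifle}
Let $\D$ be a set of clauses, $D$ a clause, and $H$ a set of variables not occurring in $D$. We say that $D$ \emph{stifles $H$ in $\D$} if, for every $h\in H$, some clause of $\D$ is contained in $D\vee h$.
\end{definition}

Once $D$ is falsified, the known clauses determine the variables of $H$, and a refutation of what remains need not mention them. The search can then set $H$ in $2^{|H|}$ ways without disturbing that refutation. In \cite{CMSS23} stifling is an assumption about the gadget. Here most of the work is to produce stifled sets inside an arbitrary formula. The proof systems are defined in Section~\ref{sec:notation}.

\begin{theorem}\label{thm:general}
Let $F$ be a CNF on $n$ variables with a resolution refutation of size at most $S$, where $S\ge\max(n,2)$. Then $F$ has a regWRTI refutation of size
\[
2^{O(\log^{12}S)}.
\]
\end{theorem}

We have not optimized the exponent. For formulas of bounded width the overhead is polynomial.

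\begin{theorem}\label{thm:width}
If in addition every clause of $F$ has at most $K$ literals, then $F$ has a regWRTI refutation of size
\[
S^{2^{O(K)}}.
\]
\end{theorem}

Theorem~\ref{thm:width} restricts only the clauses of $F$. The given refutation may have any width and any depth. In both theorems the new refutation branches only on variables of $F$.

\subsection{Consequence for clause learning}

Every regWRTI refutation is a regWRTL refutation. Every regWRTL refutation yields a pool refutation of no greater size, where pool resolution allows degenerate inferences as in \cite{VG05}; this is shown in \cite[Section~1]{BK14}. Resolution simulates all three systems. Finally, regWRTI is polynomially equivalent to the non-greedy runs of DLL-L-UP, a scheme for DPLL search that learns clauses by unit propagation and never restarts \cite[Section~5]{BHJ08}. We obtain the following.

\begin{corollary}
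Resolution, pool resolution, regWRTL, regWRTI and non-greedy DLL-L-UP are quasi-polynomially equivalent in proof size. For each fixed $K$ they are polynomially equivalent on $K$-CNFs.
\end{corollary}

Non-greedy means that the search may keep branching below a conflict, and our simulations depend on this. We make no claim about solvers that must stop at every conflict, such as those in the stricter question of Mull, Pang and Razborov \cite{MPR19}. Nor do we claim a polynomial bound for formulas of unbounded width.

\subsection{Related work}

Regular resolution is exponentially weaker than resolution \cite{AJPU07}, and the formulas witnessing this were natural candidates for separating clause learning from resolution. Bonet, Buss and Johannsen \cite{BBJ14} gave short restart-free refutations of the guarded ordering and pebbling formulas, and Buss and Ko{\l}odziejczyk \cite{BK14} did so for the Stone formulas. Buss and Thapen \cite{BT24} proposed a further candidate, whose small refutations are necessarily very irregular. Theorem~\ref{thm:general} limits the gap for every candidate.

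The closest earlier results are the simulations that modify the formula \cite{BKS04,HBPV08,BHJ08,BS14}; see \cite{BY24} for one by regular resolution. From \cite{BHJ08} we take the idea of running a counter below a conflict. Their counter consists of new variables, while ours is made from variables of $F$. We also use Davis--Putnam elimination \cite{DP60}, and branching on a frequent literal as in \cite{CEI96,BW01}.

\section{The simulation}

Sections~\ref{sec:notation} and~\ref{sec:overview} give notation and an overview. Section~\ref{sec:algorithm} describes the main construction, Section~\ref{sec:flatten} a subroutine, and Section~\ref{sec:correct} the analysis. We prove Theorem~\ref{thm:general} in Section~\ref{sec:theorems} and Theorem~\ref{thm:width} in Section~\ref{sec:width}.

\subsection{Notation}\label{sec:notation}

Logarithms are to base 2, and $\lambda=\lceil\log S\rceil$. A clause is a set of literals with no complementary pair, and $\Box$ is the empty clause. For a partial assignment $\rho$, the clause $\overline\rho$ consists of all literals that $\rho$ falsifies. A clause set $\D$ \emph{covers} $C$ if it contains a subclause of $C$, and it covers a clause set if it covers each member. Every clause set comes with a set of variables. The restriction $\D|_\rho$ deletes satisfied clauses, false literals and assigned variables.

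\subsubsection{Refutations and derivations}

A \emph{regWRTI refutation} of $F$ \cite{BHJ08} is an ordered binary tree labeled with clauses, with $\Box$ at the root. Each internal node has a pivot $x$ and the label $(C_0\setminus\{x\})\cup(C_1\setminus\{\neg x\})$, where $C_0,C_1$ label its children in either order. The step is \emph{ordinary} if $x\in C_0$ and $\neg x\in C_1$. No pivot repeats along a root-to-leaf path. Each leaf is labeled with a clause of $F$, or with the clause of an \emph{input-derived} node that comes earlier in post-order. A node is input-derived if every step in its subtree is ordinary and has a leaf as a child. The size is the number of nodes. Allowing every earlier clause at a leaf gives regWRTL.

An \emph{inference} is a pair $(C,x)$ with $x$ not occurring in $C$. Its conclusion is $C$ and its pivot is $x$. It is \emph{available} from $\D$ if $\D$ covers both $C\vee x$ and $C\vee\neg x$. A \emph{derivation} from $\D$ is a sequence of \emph{layers}, each a set of inferences available from $\D$ and the conclusions of earlier layers. Its \emph{depth} is the number of layers. It \emph{reaches} $C$ if $\D$ and the conclusions together cover $C$.

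To restrict a derivation by $\rho$, delete the inferences whose conclusion is satisfied or whose pivot is assigned, and restrict the others. The result is a derivation from $\D|_\rho$, and it reaches $C|_\rho$ for every previously reached $C$ that $\rho$ does not satisfy. This follows by induction, because if $\rho$ assigns $x$ then one of $C\vee x$ and $C\vee\neg x$ restricts to $C|_\rho$.

A CNF $G$ is \emph{$S$-easy} if it has a derivation reaching $\Box$ whose inferences, together with the clauses of $G$, number at most $S$. The clauses of $F$ used in a refutation of size at most $S$ form an $S$-easy CNF. Restrictions of $S$-easy CNFs are $S$-easy. An $S$-easy CNF has a clause of width at most $\lambda$, since otherwise a random assignment would satisfy it with positive probability.

\subsubsection{Plans and simulation terminology}

Our decision trees are ordered and never query a variable twice on a path. We identify the path to a leaf with the partial assignment it makes. A \emph{layered plan} for $\D$ is a decision tree in which each leaf carries a layer, possibly empty, such that:
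\begin{itemize}
\item[(P1)] the path to a leaf neither satisfies the conclusion nor assigns the pivot of any inference carried there;
\item[(P2)] the layers, read from left to right, form a derivation from $\D$.
\end{itemize}
It is a \emph{plan} if each leaf carries at most one inference. Its size is its number of leaves. It is \emph{$X$-free} if its queries and inferences involve no variable of $X$. A plan is \emph{closed} if the path to each leaf falsifies a clause of $\D$ or a conclusion carried by an earlier leaf. Let $\cost(\D)$ be the least size of a closed plan for $\D$. If $\D'$ covers $\D$, then $\cost(\D')\le\cost(\D)$.

To \emph{lift} a plan for $\D|_\rho$, add $\overline\rho$ to each conclusion. The lifted plan can be hung below the path $\rho$ in a plan for $\D$, and closed leaves stay closed. If it is $X$-free, it can also be hung below any extension of $\rho$ by variables of $X$.

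Closed plans are all we need. The proof of the next claim is in Appendix~\ref{app}.

\begin{claim}\label{cl:closed}
A CNF $F$ on $n\ge1$ variables has a regWRTI refutation of size $O(n\cdot\cost(F))$.
\end{claim}

\subsection{Overview of the simulation}\label{sec:overview}

Suppose first that plans need not be closed. If $\lambda$ variables were absent from the refutation, we could query them all and put one inference on each leaf. We have two ways to remove variables from a refutation.

The first is elimination. For a set $Y$ of variables, let $G^Y$ be the set of all non-tautological disjunctions $\bigvee_{\theta\in\zone^Y}E_\theta$ with $E_\theta\in G|_\theta$ for each $\theta$. In particular $G^\emptyset=G$. The following is proved in Appendix~\ref{app}.

\begin{claim}\label{cl:elim}
Let $G$ be $S$-easy.
\begin{enumerate}
\item $G^Y$ has a derivation of depth at most $2^{|Y|}S$ that reaches $\Box$ and involves no variable of $Y$. Its inferences and the clauses of $G^Y$ number at most $S^{2^{|Y|}}$ in total.
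\item For $y\in Y$ and $C\in G^Y$, the inference $(C,y)$ is available from $G^{Y\setminus\{y\}}$.
\item If $\rho$ assigns no variable of $Y$, then $(G|_\rho)^Y\subseteq G^Y|_\rho$.
\end{enumerate}
\end{claim}

We call $\D$ \emph{$i$-saturated for $G$} if it covers $G^Y$ whenever $|Y|\le i$. By part 3, this is preserved when $\D$ and $G$ are restricted together.

Elimination is affordable only for $O(\log\log S)$ variables. The second way, stifling, removes many variables cheaply.

\begin{claim}\label{cl:stifle}
Suppose that $\D$ covers $G$, that $\pi$ is a derivation from $G$ reaching $\Box$, and that $D$ stifles $H$ in $\D$. Let $\theta$ be the assignment that falsifies $D$ and sets $H$ to $1$. Then $D$ is reached by a derivation from $\D$ with two parts.
\begin{itemize}
\item The \emph{opening} has $|H|$ layers. It consists of one chain for each $E\in G$ not satisfied by $\theta$. This chain has at most $\min(|E|,|H|)$ inferences, has its pivots in $H$, and involves only variables of $E$ and $D$.
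\item The \emph{body} is $\pi|_\theta$ with $D$ added to every conclusion. It involves no variable of $H$.
\end{itemize}
Every conclusion in both parts contains $D$.
\end{claim}

\begin{proof}
Let $E\in G$ be unsatisfied by $\theta$. Its literals on variables of $D$ belong to $D$, and its literals on $H$ are negative, say $\neg h_1,\dots,\neg h_k$. Put $E_i=(E\setminus\{\neg h_1,\dots,\neg h_i\})\vee D$. The clause $E_0$ is covered, and $(E_i,h_i)$ is available from $E_{i-1}$ and $D\vee h_i$. The chain ends with $E_k=E|_\theta\vee D$. Since $\pi|_\theta$ reaches $\Box$ from $G|_\theta$, adding $D$ throughout reaches $D$ from these clauses.
\end{proof}

To obtain the clauses $D\vee h$ we use downward induction. Fix $t=\Theta(\log S)$, and consider the positive clauses on the first $m$ variables that omit exactly $t$ of them. Adding an omitted variable gives a clause of the same kind for $m+1$. So once level $m+1$ is known, each clause at level $m$ stifles its omitted variables. One tree then derives the whole of level $m$; we call this a \emph{pass}. The top level follows by brute force, and level $t$ is $\Box$.

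The passes need about $n$ successive places in the tree, and elimination supplies only polylogarithmically many. For the rest we follow a path that sets $z_1,z_2,\dots$ to $0$, and run passes in each side branch $z_p=1$, eliminating only $z_p$. The result is then $z_1\vee z_2\vee\cdots$ instead of $\Box$. However, each side branch holds many passes, so this clause is short compared with the list of variables. A few such clauses let us begin again with a list half as long.

It remains to close the plan. We falsify a short clause of $F$ one literal at a time. Below the resulting conflict every leaf is closed, so the construction above can derive the same clause without its last literal. That shorter clause closes the next branch, where we shorten it again, and so on up to the root.

\subsection{The simulation algorithm}\label{sec:algorithm}

In Sections~\ref{sec:algorithm}--\ref{sec:theorems} we assume that $S$ exceeds a large absolute constant. Put
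\[
t=2\lambda,\qquad q=4(t+2),\qquad
c_{\mathrm{out}}=\lceil\log((t+2)\lambda+1)\rceil,\qquad
c_{\mathrm{in}}=\lceil\log(q(t+1))\rceil,\qquad
c=c_{\mathrm{out}}+c_{\mathrm{in}}+6.
\]
Then $2^c=O(\lambda^4)$ and $2^cS\le2^t$. Our goal through Section~\ref{sec:correct} is the following.

\begin{claim}\label{cl:open}
There is a constant $\kappa$ with the following property. Let $G$ be $S$-easy on $n$ variables, where $\kappa\lambda^5\le n\le S$. Let $\D$ be $c$-saturated for $G$, and let $X_0$ be a set of at most two variables. Then $\D$ has an $X_0$-free plan of size $2^{O(\lambda^5)}$ that reaches $\Box$.
\end{claim}

The construction uses the following notation.
\begin{itemize}
\item $X$ is the disjoint union of $X_0$, a set $\Xo$ of $c_{\mathrm{out}}$ variables, a set $\Xn$ of $c_{\mathrm{in}}$ variables, and three variables $o_1,o_2,o_3$. Thus $|X|\le c-1$.
\item $N=\{x_1,x_2,\dots\}$ is the set of remaining variables.
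\item For $z\in N$, $\pi_z$ is the derivation from $G^{X\cup\{z\}}$ given by Claim~\ref{cl:elim}. Its depth is at most $2^t$, and $\D$ covers $G^{X\cup\{z\}}$.
\item $\PP_L$ is the set of positive clauses on $x_1,\dots,x_L$ that omit at most $t+1$ of these variables.
\item A call to $\BLOCK(L,Z)$ lists $x_1,\dots,x_L$ as $w_1,\dots,w_L$, with the members of $Z$ last, and writes $z_p=w_{L+1-p}$. For $H\subseteq\{w_1,\dots,w_m\}$ with $|H|=t$, let
\[
D(p,m,H)=\bigvee_{i\le m,\ w_i\notin H}w_i\ \vee\ \bigvee_{i<p}z_i.
\]
\end{itemize}
Algorithm~\ref{alg:main} builds a layered plan, assuming that $\PP_{|N|}$ is known. Slots are used from left to right, and unused leaves carry nothing.

\begin{algorithm}[ht]
\caption{Construction of a layered plan for $\D\cup\PP_{|N|}$}\label{alg:main}
\begin{algorithmic}[1]
\State Query all of $\Xo$, and call the leaves \emph{outer slots}
\State $L\gets|N|$
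\While{$L>q$}
  \State $\ell\gets\lceil L/q\rceil$
  \For{$b=1,\dots,t+2$}
    \State Hang $\BLOCK(L,\{x_{(b-1)\ell+1},\dots,x_{b\ell}\})$ in the next outer slot
  \EndFor
  \State $L\gets(t+2)\ell$
\EndWhile
\State Hang $\BLOCK(L,\{x_1\})$ in the next outer slot
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{The routine $\BLOCK(L,Z)$}\label{alg:block}
\begin{algorithmic}[1]
\State $m\gets L-1$
\For{$p=1,\dots,|Z|$}
  \State Query $z_p$, with $z_p=1$ on the left
  \State In the left child, query all of $\Xn$, and call the leaves \emph{inner slots}
  \For{$q$ passes, stopping early if $m=t$}
    \State $m\gets m-1$
    \State For each $H$, apply Claim~\ref{cl:stifle} to $G^{X\cup\{z_p\}}$, $\pi_{z_p}$, $D(p,m,H)$ and $H$\label{line:apply}
    \State On the $i$th of the next $t$ inner slots, put the $i$th layers of all the openings
    \State In the next inner slot, query $w_1,\dots,w_m$, ending a path early once it has $t+1$ ones
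    \State For each $H$, put its body's layers in order on the $2^t$ leaves whose ones lie in $H$\label{line:body}
  \EndFor
  \State Continue in the right child, where $z_p=0$
\EndFor
\end{algorithmic}
\end{algorithm}

A leaf in Line~\ref{line:body} may receive layers from several bodies, in which case it carries their union. The analysis will show that the layered plan has one more property:
\begin{itemize}
\item[(P3)] for each inference, at most $t+1$ variables of $N$ are assigned by the path to its leaf but absent from its conclusion.
\end{itemize}

\subsection{The \FLATTEN{} subroutine}\label{sec:flatten}

\FLATTEN{} turns a layered plan into a plan. It gives each inference its own leaf by querying variables that the conclusion omits. Conclusions that omit too few variables are derived separately in advance, together with $\PP_{|N|}$. We treat these two cases in turn.

\begin{claim}\label{cl:spread}
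Let $\E$ be a set of at most $2^u$ inferences with pivots in a set $N'$ of variables. Suppose that each conclusion omits at least $4u+3$ variables of $N'$. Then there are two decision trees on $N'$, each with at most $|N'|2^u+1$ leaves, on which the inferences can be placed at distinct leaves so that \textup{(P1)} holds.
\end{claim}

\begin{proof}
Order $N'$. For each inference, at least $2u+1$ omitted variables lie on one side of the pivot. The first tree takes the inferences for which this many precede the pivot. The second takes the rest, and is built in the same way with the order reversed.

For each inference $e$ of the first kind, independently choose a uniform assignment $\alpha_e$ to $N'$ among those that satisfy no literal of its conclusion. Let $\beta_e$ be the part of $\alpha_e$ before the pivot. It contains at least $2u+1$ uniform bits. So for $f\ne e$, the probability that $\alpha_f$ extends $\beta_e$ is at most $2^{-2u-1}$. By a union bound there is a choice in which this happens for no pair. The strings $\beta_e$ are then distinct and prefix-free. They are therefore leaves of a tree of the stated size that queries $N'$ in order. Place $e$ at $\beta_e$.
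\end{proof}

\begin{claim}\label{cl:long}
Let $G'$ be an unsatisfiable CNF on $N$, where $u+r\le|N|\le2^u$. Let $\W$ be a set of at most $2^u$ clauses on $N$, each omitting at most $r$ variables. Then there are three decision trees on $N$, of size $2^{O(u+r)}$, whose leaves carry at most one inference each and satisfy \textup{(P1)}. Read in succession, they form a derivation from $G'$ that reaches every clause of $\W$.
\end{claim}

\begin{proof}
Put $k=u+r$ and fix $U=\{y_1,\dots,y_k\}\subseteq N$. For $C\in\W$, let $C^-$ be $C$ without its literals on $U$. Let $\Gamma$ be the set of assignments to $N\setminus U$ that falsify some $C^-$, so $|\Gamma|\le2^k$. For $0\le i\le k$, let $\W_i$ consist of the clauses $\overline{\gamma\cup\theta}$, where $\gamma\in\Gamma$ and $\theta$ assigns $y_{i+1},\dots,y_k$.

The CNF $G'$ covers $\W_0$, since every total assignment falsifies one of its clauses. For $i\ge1$ and $C\in\W_i$, the inference $(C,y_i)$ is available from $\W_{i-1}$. The clauses of $\W_i$ correspond to distinct total assignments to $N\setminus\{y_1,\dots,y_i\}$. Hence there is a tree $T_i$ on these variables, with at most $|N|4^k+1$ leaves, that carries each of these inferences at its own leaf.

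The first tree is $T_1$. The second is a path querying $y_1,\dots,y_{k-1}$ and continuing to the right, with $T_i$ hung at the left child of the node that queries $y_{i-1}$. This respects (P1), as $T_i$ is free of $y_1,\dots,y_{i-1}$. Together these trees reach $\W_k$.

Each $C^-$ follows from $\W_k$ by fewer than $2^r$ inferences, which resolve away the variables of $N\setminus U$ that it omits. These inferences involve no variable of $U$, and there are at most $2^k$ of them in all. The third tree queries $U$ and carries them in order.
\end{proof}

Now let $Q$ be the layered plan of Algorithm~\ref{alg:main}. Choose an integer $u\ge t$ such that $2^u$ bounds the sum of $|N|$, $|\PP_{|N|}|$, and the numbers of leaves and inferences of $Q$. Put $r=4u+t+3$, and call a clause on $N$ \emph{long} if it omits at most $r$ variables of $N$. Let $\W$ consist of $\PP_{|N|}$ and the long conclusions of $Q$. \FLATTEN{} proceeds as follows.
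\begin{itemize}
\item It queries $o_1$ and $o_2$. At the first three leaves it hangs the trees of Claim~\ref{cl:long} for $G'=G^X$ and $\W$.
\item At the fourth leaf it hangs $Q$, with all inferences that have long conclusions deleted.
\item At each leaf of $Q$ it queries $o_3$, and hangs the two trees of Claim~\ref{cl:spread} for the layer at that leaf. Here $N'$ is the set of variables of $N$ unassigned at the leaf.
\end{itemize}

\subsection{Correctness}\label{sec:correct}

We begin with a single call to \BLOCK.

\begin{claim}\label{cl:block}
Suppose that $t+2\le L\le q|Z|$, and that $\PP_L$ is covered before the call $\BLOCK(L,Z)$. Then the call satisfies \textup{(P1)--(P3)}, its inferences involve only variables of $N$, and it reaches $z_1\vee\dots\vee z_{|Z|-1}$.
\end{claim}

\begin{proof}
Iteration $p$ begins with $m=\max(t,L-1-(p-1)q)$. If it performs a pass, then $m\le L-p$, so $w_1,\dots,w_m$ are distinct from $z_1,\dots,z_p$. Each pass uses $t+1$ inner slots, and at least $q(t+1)$ are available.

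We maintain that, between passes, $D(p,m,H)$ is covered for every $H$. Initially these clauses lie in $\PP_L$. Increasing $p$ only adds a literal to them. After $m$ is decreased, we have for each $h\in H$
\[
D(p,m,H)\vee h=D\bigl(p,\,m+1,\,(H\setminus\{h\})\cup\{w_{m+1}\}\bigr),
\]
and the right side is covered. So $D(p,m,H)$ stifles $H$, and Line~\ref{line:apply} is justified. Each body has at most $2^t$ layers, and they appear in order after its opening. This proves (P2) and restores the invariant. Since $q|Z|\ge L$, the value of $m$ reaches $t$. At that point the covered clause is $z_1\vee\dots\vee z_{p-1}$ for some $p\le|Z|$.

We check (P1) and (P3) for an inference belonging to $H$. The path to its inner slot assigns $\Xo\cup\Xn$, sets $z_p=1$, and sets $z_1,\dots,z_{p-1}$ to $0$. The inference involves no variable of $X\cup\{z_p\}$, and its conclusion contains $D(p,m,H)$. Thus this path does not satisfy the conclusion.
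\begin{itemize}
\item In the opening, the pivot lies in $H$ and is unassigned. The only assigned variable of $N$ absent from the conclusion is $z_p$.
\item In the body, the path also assigns $w_1,\dots,w_m$. Those outside $H$ are set to $0$ and occur positively in the conclusion. Those in $H$ do not occur in the inference. The pivot lies outside $H$ and outside the variables of $D(p,m,H)$, so it is unassigned. The assigned variables of $N$ absent from the conclusion are $z_p$ and the members of $H$.\qedhere
\end{itemize}
\end{proof}

\begin{claim}\label{cl:layered}
Algorithm~\ref{alg:main} builds a layered plan for $\D\cup\PP_{|N|}$ that satisfies \textup{(P3)} and reaches $\Box$.
\end{claim}

\begin{proof}
We maintain that $L\ge t+2$ and that $\PP_L$ is covered. If $L>q$, then
\[
t+2\le(t+2)\ell\le L/4+q/4\le L/2.
\]
So the $t+2$ blocks lie among $x_1,\dots,x_L$, and by Claim~\ref{cl:block} the disjunction of each block is reached. A clause of $\PP_{(t+2)\ell}$ omits at most $t+1$ variables, so it contains a whole block and is covered. The loop runs at most $\lambda$ times, so there are enough outer slots. The last call has $L\le q$ and $|Z|=1$, and it reaches $\Box$.
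\end{proof}

\begin{observation}\label{obs:size}
We may take $u=O(\lambda^5)$.
\end{observation}

\begin{proof}
There are at most $((t+2)\lambda+1)n$ passes. Each treats at most $n^t$ sets $H$, with at most $(t+1)S^{2^c}$ inferences for each. The layered plan has at most $2^c(n+1)^{t+3}$ leaves, and $|\PP_{|N|}|\le(n+1)^{t+1}$. Now use $n\le S$ and $2^c=O(\lambda^4)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:open}]
Apply \FLATTEN{} to the layered plan of Claim~\ref{cl:layered}. By Observation~\ref{obs:size}, a large enough $\kappa$ ensures $|N|\ge u+r$. The CNF $G^X$ is unsatisfiable and covered by $\D$, so Claim~\ref{cl:long} applies. The first three trees therefore supply $\PP_{|N|}$ and all the deleted conclusions.

Each remaining conclusion omits at least $r+1$ variables of $N$. By (P3), at least $4u+3$ of these are unassigned at its leaf, so Claim~\ref{cl:spread} applies. The order of inferences within a layer is irrelevant to (P2), and no inference involves $o_1$, $o_2$ or $o_3$. We obtain a plan for $\D$ of size $2^{O(u)}$ that reaches $\Box$ and never involves $X_0$.
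\end{proof}

\subsection{Simulation theorems}\label{sec:theorems}

We now pass from plans to closed plans, using three rules.

\begin{claim}\label{cl:rules}
Let $\D$ be a clause set. In parts 2 and 3, let $A=a_1\vee\dots\vee a_k$ be a clause covered by $\D$, where $k\ge1$, and let $V$ be its set of variables.
\begin{enumerate}
\item For each variable $x$, $\cost(\D)\le\cost(\D|_{x=0})+\cost(\D|_{x=1})$.
\item If $Q$ is a $V$-free plan for $\D$ with set of conclusions $\D'$, then
\[
\cost(\D)\le|Q|+\sum_{\theta\in\zone^V}\cost\bigl((\D\cup\D')|_\theta\bigr).
\]
\item Let $\rho_j$ be the assignment falsifying $a_1,\dots,a_j$. Suppose that for each $1\le j\le k$ there is a plan $Q_j$ for $\D|_{\rho_{j-1}}$ that reaches $\Box$ and is free of the variables of $a_j$ and, if $j<k$, of $a_{j+1}$. Then $\cost(\D)\le1+\sum_j|Q_j|$.
\end{enumerate}
\end{claim}

\begin{proof}
For part 1, query $x$ and lift the two closed plans.

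For part 2, query all of $V$, with the assignment that falsifies $A$ leftmost, and hang $Q$ there. All its leaves are closed, because their paths falsify $A$. At each other leaf $\theta$, hang a lifted closed plan for $(\D\cup\D')|_\theta$.

For part 3, query $a_1,\dots,a_k$ along a path, always continuing to the left with the literal false. From left to right the leaves are $\tau_k,\dots,\tau_0$, where $\tau_k=\rho_k$, and for $j<k$ the path $\tau_j$ extends $\rho_j$ by making $a_{j+1}$ true. For $j\ge1$, hang the lift of $Q_j$ at $\tau_j$. This is allowed because $Q_j$ is free of the variables that $\tau_j$ adds to $\rho_{j-1}$. The lift reaches $\overline{\rho_{j-1}}$, and so closes every leaf at or below $\tau_{j-1}$. The leaves below $\tau_k$ are closed by $A$.
\end{proof}

Claim~\ref{cl:open} assumes saturation. The next claim lets us arrange this at the top of the tree, one layer at a time.

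\begin{claim}\label{cl:learn}
Let $\D$ have at most $S$ variables and cover an $S$-easy CNF. Let $\E$ be a set of at most $2^u$ inferences available from $\D$, where $u\ge\lambda$, and let $\D'$ be the set of their conclusions. If $\cost((\D\cup\D')|_\rho)\le T$ for every partial assignment $\rho$, then $\cost(\D)\le2^{O(\lambda u^2)}T$.
\end{claim}

\begin{proof}
We apply parts 1 and 2 of Claim~\ref{cl:rules} recursively, keeping a current assignment $\rho$ and a current clause set. An inference of $\E$ is \emph{pending} if $\rho$ neither satisfies its conclusion nor assigns its pivot, and its restricted conclusion is not yet covered. The restrictions of pending inferences are available. If none is pending, the current set covers $(\D\cup\D')|_\rho$ and has cost at most $T$.

If at most $2u$ variables remain, querying them all gives cost at most $4^u$. If the current set contains $\Box$, its cost is $1$. Otherwise choose a covered clause $A$ with between $1$ and $\lambda$ literals, and a set $U$ of $u$ other variables. There are two cases.
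\begin{itemize}
\item At least half of the pending inferences avoid both $A$'s variables and $U$. Query $U$ and put these inferences on distinct leaves. Use this plan in part 2. In each of the at most $2^\lambda$ subproblems, at most half as many inferences are pending.
\item Otherwise, one of these at most $2u$ variables occurs in at least a $1/(4u)$ fraction of the pending inferences. Each such inference stops being pending under at least one value of the variable. Apply part 1. In one subproblem the number pending drops by at least a $1/(8u)$ fraction.
\end{itemize}
Call the subproblems with a guaranteed drop \emph{reducing}. Each problem has at most $2^\lambda$ reducing subproblems and at most one other. A branch of the recursion has length at most $S$. It has at most $8u(u+1)$ reducing steps, since $2^u(1-1/(8u))^{8u(u+1)}<1$. A node is determined by its depth and by the positions and choices of its reducing steps. So there are at most $(S+1)(S2^\lambda+1)^{8u(u+1)}=2^{O(\lambda u^2)}$ nodes, and each contributes at most $T+4^u$.
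\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For $0\le i\le c$, let $T_i$ be the largest cost of a clause set $\D$ on at most $S$ variables that is $i$-saturated for some $S$-easy $G$.

We first show that $T_c=2^{O(\lambda^5)}$. If there are at most $\kappa\lambda^5+\lambda$ variables, query them all. Otherwise take $A\in G$ of width at most $\lambda$; we may assume $A\ne\Box$. In the notation of Claim~\ref{cl:rules}, each $\D|_{\rho_{j-1}}$ is $c$-saturated for $G|_{\rho_{j-1}}$. Claim~\ref{cl:open} supplies the plans $Q_j$, and part 3 of Claim~\ref{cl:rules} gives the bound.

Next let $1\le i\le c$, and let $\D$ be $(i-1)$-saturated for $G$. Let $\E$ consist of the inferences $(C,y)$ with $C\in G^Y$, $|Y|=i$ and $y\in Y$. By Claim~\ref{cl:elim} they are available from $\D$, and there are at most $cS^cS^{2^c}=2^{O(\lambda^5)}$ of them. Adding their conclusions gives an $i$-saturated set, whose restrictions are also $i$-saturated. Claim~\ref{cl:learn} now gives $T_{i-1}\le2^{O(\lambda^{11})}T_i$.

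Since $c\le\lambda$, we get $\cost(F)\le T_0\le2^{O(\lambda^{12})}$. Apply Claim~\ref{cl:closed}.
\end{proof}

\subsection{A polynomial simulation for bounded width}\label{sec:width}

For $K$-CNFs we can afford to eliminate all the variables of a clause, and part 2 of Claim~\ref{cl:rules} multiplies the cost by only a constant. We will use that rule $O(\log S)$ times. The stifled sets will come from clauses on disjoint variables.

Fix $K\ge1$. The parameters in this subsection are new. Put $k=K2^K$ and $\sigma=2^K\lambda$, and define
\[
m_0=1,\quad m_j=10(m_{j-1}+\sigma),\qquad R_0=0,\quad R_j=R_{j-1}+1+(k+2)m_{j-1}.
\]
Both $m_K$ and $R_K$ are at most $2^{O(K)}\lambda$.

Consider the following game on a clause set. We are given pairwise disjoint sets $V_1,V_2,\dots$, each the variable set of a nonempty clause of width at most $K$ in the set. We are also given spare sets $U_1,\dots,U_{k+1}$ of $2m_K$ variables each, disjoint from one another and from the $V_i$. In round $i$ we present a $V_i$-free plan and add its conclusions. An opponent then assigns $V_i$, and the clause set is restricted accordingly. We win when the set contains $\Box$. By part 2 of Claim~\ref{cl:rules}, a strategy that wins in $R$ rounds with plans of size at most $P$ shows that the cost is at most $(P+1)2^{K(R+1)}$.

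A derivation chosen during the game is always restricted by the opponent's later moves before we use it. A derivation that has at most $4^{m_K}$ inferences and avoids $V_i\cup U_b$ can be played in round $i$: query $U_b$ and put its inferences on the leaves in order.

\begin{claim}\label{cl:game}
Let $0\le j\le K$. Suppose that the current set covers an $S$-easy $K$-CNF. Suppose also that it contains $m_j$ clauses of width at most $j$, whose variable sets are disjoint from one another and from all the $V_i$ and $U_b$. Then we can win within $R_j$ further rounds, using plans of size at most $2^{(j+2)m_K}$.
\end{claim}

\begin{proof}
We use induction on $j$. If one of the clauses is empty we have already won, which settles $j=0$. Otherwise put $m=m_j$ and choose a literal from each clause. After renaming, these are variables $y_1,\dots,y_m$, forming a set $Y$. For $I\subseteq[m]$ write $D_I=\bigvee_{i\in I}y_i$.

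\medskip\noindent\textbf{Assignments with many zeros.}
Let $\gamma\in\zone^Y$ have at least $m_{j-1}$ zeros. Restricting by $\gamma$ shortens at least $m_{j-1}$ of the chosen clauses, so the induction hypothesis gives a strategy for the restricted set. We play all these strategies at once. In each round we query $Y$, and below each such $\gamma$ we hang the lift of the plan that its strategy prescribes. This has size at most $2^m2^{(j+1)m_K}$. After $R_{j-1}$ rounds, every such clause $\overline\gamma$ is covered.

Each $D_I$ with $|I|=m_{j-1}$ follows from these clauses by fewer than $2^m$ inferences on $Y$. We derive all of them in one more round, using $U_1$.

\medskip\noindent\textbf{Reducing the number of zeros.}
Let $0\le a<m_{j-1}$, and suppose that every $D_I$ with $|I|=a+1$ is covered. We cover every $D_I$ with $|I|=a$ in $k+2$ rounds. Let $V$ be the set that the opponent will assign in the last of these rounds. Let $G$ be the current restriction of the $S$-easy $K$-CNF. For $|I|=a$, the clause $D_I$ stifles $\{y_i:i\notin I\}$. We will play the opening and body that Claim~\ref{cl:stifle} gives for $G^V$, with the derivation of Claim~\ref{cl:elim}.

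The first $k+1$ rounds supply $G^V$ and the openings. Fix $I$ and $E\in G^V$, and note that $|E|\le k$. Repeated use of part 2 of Claim~\ref{cl:elim} reaches $E$ from $G$ with fewer than $2^K$ inferences, involving only $V$ and the variables of $E$. Follow this by the chain for $E$ in the opening for $I$, if there is one. The resulting derivation involves at most $k$ variables outside $V\cup Y$.

Pair the $b$th of these $k+1$ rounds with $U_b$. The $k+1$ sets of the form $V_i\cup U_b$ so obtained are disjoint from one another and from $V\cup Y$. Hence the derivation for $(I,E)$ avoids one of them, and we play it in that round. Over all pairs $(I,E)$ there are at most $2^m2^\sigma(2^K+k)\le4^m$ inferences, so each round has enough leaves.

In the last round we query $Y$ and play the bodies, which are $V$-free. The body for $I$ has at most $2^\sigma$ inferences. By stifling, each of them satisfies (P1) at all $2^{m-a}$ leaves where $D_I$ is false. Since $a\le m/10$ and $\sigma\le m/10$,
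\[
\binom ma2^\sigma\le2^{m/2}\,2^{m/10}\le2^{m-a}.
\]
So we can greedily reserve $2^\sigma$ suitable leaves for each $I$, with no leaf reserved twice. Place each body on its leaves from left to right. This reaches every $D_I$ with $|I|=a$.

Performing this step for $a=m_{j-1}-1,\dots,0$ reaches $D_\emptyset=\Box$. The total number of rounds is at most $R_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
We show by induction on $K$ that an $S$-easy $K$-CNF $G$ has cost at most $S^{2^{O(K)}}$. If $\Box\in G$, the cost is $1$; this includes the case $K=0$. Otherwise put
\[
M=m_K+R_K+2(k+1)m_K\le2^{O(K)}\lambda,
\]
and take a maximal family of clauses of $G$ with pairwise disjoint variable sets.

Suppose that the family has at least $M$ members. Use $R_K$ of them for the sets $V_i$, and $m_K$ others for the hypothesis of Claim~\ref{cl:game}. Form the sets $U_b$ by taking one variable from each of $2(k+1)m_K$ further members. The claim gives
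\[
\cost(G)\le\bigl(2^{(K+2)m_K}+1\bigr)2^{K(R_K+1)}\le S^{2^{O(K)}}.
\]

Otherwise the family has fewer than $KM$ variables, and by maximality every clause of $G$ contains one of them. Query them all. Each restriction is an $S$-easy $(K-1)$-CNF, so by part 1 of Claim~\ref{cl:rules} the cost is at most $2^{KM}$ times the bound for $K-1$. Summed over all widths up to $K$, the exponents of $S$ remain $2^{O(K)}$. Claim~\ref{cl:closed} completes the proof.
\end{proof}

\begin{thebibliography}{CMSS23}
\small
\bibitem[AFT11]{AFT11} A.~Atserias, J.~K. Fichte and M.~Thurley. Clause-learning algorithms with many restarts and bounded-width resolution. \emph{J. Artif. Intell. Res.} 40, 2011.
\bibitem[AJPU07]{AJPU07} M.~Alekhnovich, J.~Johannsen, T.~Pitassi and A.~Urquhart. An exponential separation between regular and general resolution. \emph{Theory of Computing} 3, 2007.
\bibitem[BBJ14]{BBJ14} M.~L. Bonet, S.~Buss and J.~Johannsen. Improved separations of regular resolution from clause learning proof systems. \emph{J. Artif. Intell. Res.} 49, 2014.
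\bibitem[BHJ08]{BHJ08} S.~Buss, J.~Hoffmann and J.~Johannsen. Resolution trees with lemmas: resolution refinements that characterize DLL algorithms with clause learning. \emph{Log. Methods Comput. Sci.} 4(4:13), 2008.
\bibitem[BK14]{BK14} S.~Buss and L.~A. Ko{\l}odziejczyk. Small stone in pool. \emph{Log. Methods Comput. Sci.} 10(2:16), 2014.
\bibitem[BKS04]{BKS04} P.~Beame, H.~Kautz and A.~Sabharwal. Towards understanding and harnessing the potential of clause learning. \emph{J. Artif. Intell. Res.} 22, 2004.
\bibitem[BS14]{BS14} P.~Beame and A.~Sabharwal. Non-restarting SAT solvers with simple preprocessing can efficiently simulate resolution. AAAI 2014.
\bibitem[BT24]{BT24} S.~Buss and N.~Thapen. A simple supercritical tradeoff between size and height in resolution. ECCC TR24-001, 2024.
\bibitem[BW01]{BW01} E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow---resolution made simple. \emph{J. ACM} 48(2), 2001.
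\bibitem[BY24]{BY24} S.~Buss and E.~Yolcu. Regular resolution effectively simulates resolution. arXiv:2402.15871, 2024.
\bibitem[CEI96]{CEI96} M.~Clegg, J.~Edmonds and R.~Impagliazzo. Using the Groebner basis algorithm to find proofs of unsatisfiability. STOC 1996.
\bibitem[CMSS23]{CMSS23} A.~Chattopadhyay, N.~S. Mande, S.~Sanyal and S.~Sherif. Lifting to parity decision trees via stifling. ITCS 2023.
\bibitem[DP60]{DP60} M.~Davis and H.~Putnam. A computing procedure for quantification theory. \emph{J. ACM} 7(3), 1960.
\bibitem[HBPV08]{HBPV08} P.~Hertel, F.~Bacchus, T.~Pitassi and A.~Van Gelder. Clause learning can effectively p-simulate general propositional resolution. AAAI 2008.
\bibitem[MPR19]{MPR19} N.~Mull, S.~Pang and A.~Razborov. On CDCL-based proof systems with the ordered decision strategy. arXiv:1909.04135, 2019.
\bibitem[PD11]{PD11} K.~Pipatsrisawat and A.~Darwiche. On the power of clause-learning SAT solvers as resolution engines. \emph{Artif. Intell.} 175(2), 2011.
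\bibitem[VG05]{VG05} A.~Van Gelder. Pool resolution and its relation to regular resolution and DPLL with clause learning. LPAR 2005.
\end{thebibliography}

\appendix
\section{Deferred proofs}\label{app}

\begin{proof}[Proof of Claim~\ref{cl:closed}]
We process the leaves of a closed plan from left to right. Call a clause \emph{known} if it belongs to $F$ or labels an input-derived node already built. We maintain that the known clauses cover every conclusion processed so far.

Since the plan is closed, the path to the current leaf falsifies a known clause $B$. If the leaf carries nothing, label it $B$. If it carries $(C,x)$, extend it by a path that falsifies the unassigned literals of $C$, and label the side leaves $B$. By (P1), the path now falsifies $C$ and leaves $x$ unassigned. If a known clause is contained in $C$, use it as the last leaf. Otherwise, the known clauses that cover $C\vee x$ and $C\vee\neg x$ contain $x$ and $\neg x$ respectively. Query $x$ and use them as the two leaves. This is an ordinary step with two leaves as children, so its node is input-derived. Its label is contained in $C$, which maintains the invariant.

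Label every other internal node by the rule of regWRTI, taking the queried variable as the pivot and $C_b$ as the label of the child where it has value $b$. By induction from the leaves, each label is falsified by the path to its node. The root is therefore labeled $\Box$. No pivot repeats on a path, and each leaf of the plan has contributed $O(n)$ nodes.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:elim}]
\emph{Part 1.} For each $\theta\in\zone^Y$, list the clauses of $G|_\theta$, followed by the conclusions of a derivation of $\Box$ from it. The list has at most $S$ entries and contains $\Box$. Give rank $0$ to the clauses of $G|_\theta$, and give each conclusion its position as its rank. The rank of a tuple $(C_\theta)_\theta$, with one entry from each list, is the sum of the ranks of its entries. There are at most $S^{2^{|Y|}}$ tuples, each of rank at most $2^{|Y|}S$.

We build layers so that the first $j$ of them reach the disjunction of every tuple of rank at most $j$, unless it is tautological. For $j=0$ these disjunctions form $G^Y$. Take a tuple of rank $j>0$ with non-tautological disjunction $C$. Some entry $C_\theta$ is the conclusion of an inference with a pivot $x$, so its list has entries $C'\subseteq C_\theta\vee x$ and $C''\subseteq C_\theta\vee\neg x$ of smaller rank. Substituting $C'$ or $C''$ for $C_\theta$ gives two tuples of smaller rank. If $x$ occurs in $C$, the disjunction of one of them is contained in $C$, and nothing is needed. Otherwise their disjunctions are contained in $C\vee x$ and $C\vee\neg x$, and we put $(C,x)$ in layer $j$. The tuple of empty clauses shows that $\Box$ is reached.

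\emph{Part 2.} Write $C=\bigvee_\theta B_\theta|_\theta$ with $B_\theta\in G$, and let $\theta'$ be $\theta$ with $y$ left unassigned. The disjunction of $B_\theta|_{\theta'}$ over all $\theta$ with $\theta(y)=0$ is contained in $C\vee y$. It is therefore non-tautological, and it belongs to $G^{Y\setminus\{y\}}$. The assignments with $\theta(y)=1$ give a subclause of $C\vee\neg y$ in the same way.

\emph{Part 3.} A clause of $(G|_\rho)^Y$ has the form $\bigvee_\theta B_\theta|_{\rho\cup\theta}$, where $B_\theta\in G$ is not satisfied by $\rho\cup\theta$. The disjunction $\bigvee_\theta B_\theta|_\theta$ adds only literals that $\rho$ falsifies. So it is non-tautological, belongs to $G^Y$, and restricts under $\rho$ to the given clause.
\end{proof}

\end{document}
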